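# The Memory Cost of Testing a Linear Hypothesis in Gaussian Linear Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the memory needed to test one linear hypothesis from a stream of independent observations of a $p$-dimensional Gaussian linear model. When the design covariance is known, the memory need not grow with $p$. We show that when it is unknown, even with condition number two, testing one coefficient takes almost as much memory as storing all of them. Every test that detects a small fixed deviation $\delta$ with $n\ge p$ observations, $L$ passes and $s$ bits satisfies $nLs\ge p^{2-O(1/\log(1/\delta))}$. Together with a sketched test, this identifies the memory requirement at linear sample size as $p^{1-\Theta(1/\log(1/\delta))}$ bits. In contrast, $O(\log p)$ qubits suffice with $O(p)$ observations and one pass. The significance test for a regression coefficient therefore exhibits an unconditional exponential quantum advantage in memory on i.i.d. Gaussian data.

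## 1 Introduction

Large regression data sets are often processed one observation at a time, with only a summary carried forward. The size of that summary is then a statistical resource, like the sample size. Consider the model

$$y_i=x_i^\top\beta_*+\varepsilon_i,\qquad i=1,\dots,n, \tag{1.1}$$

where $x_i\sim\mathcal N(0,\Sigma_X)$ in $\mathbb R^p$ and $\varepsilon_i\sim\mathcal N(0,\sigma^2)$ are all independent. For a given unit vector $a$ and a number $g_0$, we wish to test

$$H_0:\ a^\top\beta_*=g_0\qquad\text{against}\qquad H_1:\ |a^\top\beta_*-g_0|\ge\delta. \tag{1.2}$$

No sparsity is assumed. Least squares keeps about $p^2$ numbers, and stochastic gradient methods keep at least $p$ (Chen et al., 2020). The answer to (1.2), however, is a single bit. When $\Sigma_X$ is known, the moment condition of Zhu and Bradic (2018) reduces the problem to one running average. Can a test also avoid storing a $p$-dimensional vector when $\Sigma_X$ is unknown?

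This article shows that the answer depends on the kind of memory. The following table summarizes the results for small fixed $\delta$ and one pass.

| Covariance | Memory type | Observations | Memory size |
|---|---|---|---|
| known | classical | $O(1)$ | $O(1)$ bits |
| unknown | classical | $O(p)$ | $p^{1-\Theta(1/\log(1/\delta))}$ bits, necessary and sufficient |
| unknown | quantum | $O(p)$ | $O(\log p)$ qubits suffice |

Moreover, a classical test with logarithmic memory needs almost $p^2$ observations.

The difficulty in the lower bound is that $a^\top\beta_*$ can be sensitive to a hidden direction only if that direction is linked, through correlations, to the known directions of $a$ and of the response. Part of the hidden structure is therefore learnable under both hypotheses, and a comparison with pure noise fails. We instead bound the derivatives of the rejection probability uniformly over covariance matrices, and show that the effect of these links decays geometrically along a chain.

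### 1.1 Relation to existing literature

Memory lower bounds for regression have concerned the recovery of the whole parameter or of a predictor; see Steinhardt and Duchi (2015), Sharan et al. (2019), Dagan et al. (2019) and Brown et al. (2022). For decision problems, Dagan and Shamir (2018) prove a quadratic memory–sample tradeoff for detecting a weakly correlated pair of coordinates at an unknown location. Garg et al. (2020) and Dudeja and Hsu (2024) treat other planted models. These results do not cover a prespecified coefficient. For (1.2), we know of no earlier memory lower bound that grows polynomially with $p$.

Without memory constraints, polynomial approximation of $\Sigma_X^{-1}$ permits estimation of functionals of dense models (Kong and Valiant, 2018). Lu (2026) studies linear functionals in the dense proportional regime. Our classical test combines polynomial approximation with random sketching.

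Exponential quantum advantages in streaming memory were first shown for specially designed problems (Gavinsky et al., 2008; Le Gall, 2009), and Jain and Nayak (2014) asked for a natural example. Kallaugher et al. (2024) gave one for directed cuts in worst-case graph streams. The closest work is Zhao et al. (2026), who obtain exponential advantages for linear systems and classification from sampled data, using sparse instances that encode a Boolean oracle problem. Our separation holds within the i.i.d. Gaussian linear model. Here every observation depends on all the hidden parameters at once, so the usual reduction, in which each player generates its own part of the stream, does not apply.

The proofs adapt several known ideas. Chains of hidden vectors, and exponents of the form $1-1/k$, appear in the Forrelation problem of Aaronson and Ambainis (2018). Bansal and Sinha (2021) analyze that problem by Gaussian interpolation and integration by parts. Moment inequalities are applied to rectangles by Girish et al. (2021), and Fourier growth of branching programs is studied by Reingold et al. (2013). The quantum test is related to quantum matrix inversion (Harrow et al., 2009; Ta-Shma, 2013) and to randomized Hamiltonian simulation (Campbell, 2019).

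### 1.2 Notation and organization of the article

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Euclidean norm of a matrix or tensor, and $\|\cdot\|_{L^b}$ for the $b$th moment norm. The letters $c,C$ denote positive absolute constants. Put $d=p+1$ and $w_i=(x_i^\top,y_i)^\top\in\mathbb R^d$, and let $\Gamma$ be the covariance of $w_i$. With $\bar a=(a^\top,0)^\top$, block inversion gives

$$e_d^\top\Gamma^{-1}e_d=\sigma^{-2},\qquad \bar a^\top\Gamma^{-1}e_d=-\sigma^{-2}a^\top\beta_*. \tag{1.3}$$

Section 2 treats classical memory and Section 3 treats quantum memory. Section 4 gives two applications. The proofs of the theorems are in Appendix A.

## 2 Testing $H_0:\ a^\top\beta_*=g_0$ with classical memory

### 2.1 Streaming tests

A *classical test with $s$ bits and $L$ passes* reads $w_1,\dots,w_n$ in order, $L$ times, and maintains a state in $\{0,1\}^s$, where $s\ge1$. The new state is an arbitrary measurable function of the old state, the current observation, the time and a random seed. The decision depends on the final state and the seed. As is usual in memory–sample tradeoffs, only the information carried between observations is charged.

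**Assumption 1.** The eigenvalues of $\Sigma_X$ and the variance $\sigma^2$ lie in $[1,2]$, and $\|\beta_*\|\le1$.

Throughout, $\|a\|=1$ and $|g_0|\le1/2$. A test is *$\delta$-reliable* if both of its error probabilities for (1.2) are at most $1/3$ whenever Assumption 1 holds.

*Remark 1.* If $\Sigma_X$ is known, the feature $z_i=a^\top\Sigma_X^{-1}x_i$ satisfies $Ez_iy_i=a^\top\beta_*$ and $Ez_i^2y_i^2\le12$. Up to scaling, it is the feature of Zhu and Bradic (2018). Averaging $O(\delta^{-2})$ rounded products gives a reliable test with $O(\log(1/\delta))$ bits.

### 2.2 A hidden chain

Fix $k\ge1$ and put $m=\lfloor(p-1)/2\rfloor$. Choose mutually orthogonal $m$-dimensional subspaces $E_1,E_2\subset\mathbb R^d$, both orthogonal to $\bar a$ and $e_d$. Let $P_j$ be the projection onto $E_1$ for $1\le j\le k$, and onto $E_2$ for $k<j\le2k$. Define

$$u_0=\bar a,\qquad u_j\sim\mathcal N(0,P_j/m)\ \text{ independently for }1\le j\le2k,\qquad u_{2k+1}=e_d.$$

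Let $M_\tau$, $\tau\in[0,1]$, be positive semidefinite tridiagonal matrices indexed by $0,\dots,2k+1$, with absolute row sums at most $\mu$, where $\mu\ge1$. The entries $(k,k+1)$ and $(k+1,k)$ are proportional to $\tau$, and the other entries do not depend on $\tau$. With $U=(u_0,\dots,u_{2k+1})$, set

$$\Gamma_\tau=I_d+UM_\tau U^\top. \tag{2.1}$$

At $\tau=1$, a chain of correlations joins $a^\top x_i$ to $y_i$. At $\tau=0$, its middle link is absent. For a given test, let $\Psi(\tau)$ be the rejection probability when $U$ is drawn once and the observations are then i.i.d. $\mathcal N(0,\Gamma_\tau)$.

**Theorem 1.** *There is an absolute constant $c>0$ such that the following holds for all $p\ge8$. If a classical test satisfies*

$$(n\vee p)\,Ls\le \frac{c\,p^{2-2/k}}{\mu^4k^8\log^2p},$$

*then $|\Psi(1)-\Psi(0)|\le3/20$.*

### 2.3 Test statistic

We now describe a test whose memory is sublinear in $p$. Put $\ell=\lceil\log_3(4/\delta)\rceil$ and $r=\lceil14p^{1-1/\ell}\rceil$. Divide $n=\ell p$ observations into $\ell$ batches of size $p$, and let $\hat\Sigma_j$ be the average of $x_ix_i^\top$ over batch $j$. Take independent vectors $\xi_{jt}\sim\mathcal N(0,I_p)$ from the seed. Starting from $v_0=a$, define

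$$v_j=\frac1r\sum_{t=1}^r c_{jt}\,\xi_{jt},\qquad c_{jt}=\xi_{jt}^\top\Big(I_p-\frac23\hat\Sigma_j\Big)v_{j-1},\qquad 1\le j<\ell. \tag{2.2}$$

Only the scalars $c_{jt}$ are stored, and each is a running sum. Put $v=\frac23\sum_{j=0}^{\ell-1}v_j$, and let $\hat\theta$ be the average of $(v^\top x_i)y_i$ over the last batch. We reject $H_0$ if $|\hat\theta-g_0|>\delta/2$. The vector $v$ is far from $\Sigma_X^{-1}a$, but its error in any fixed direction is small.

### 2.4 Theoretical properties

**Theorem 2.** *There are absolute constants $c,p_0>0$ with the following property. Let $p\ge p_0$, $p^{-1/3}\le\delta\le49^{-2}$ and $k=\lfloor\log_{49}(1/\delta)\rfloor-1$. For every $a$ and $g_0$, every $\delta$-reliable classical test satisfies*

$$(n\vee p)\,Ls\ \ge\ \frac{c\,p^{2-2/k}}{k^8\log^2p}.$$

**Theorem 3.** *Fix $\delta\in(0,1)$. For all large $p$, the test of Section 2.3 has a $\delta$-reliable implementation with one pass, $n=\ell p$ observations and $O(\ell^2p^{1-1/\ell}\log p)$ bits.*

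For fixed $\delta\le49^{-2}$, let $s_*(p)$ be the least memory of a $\delta$-reliable one-pass test with $\ell p$ observations. The two theorems give

$$1-\frac2k\ \le\ \liminf_{p\to\infty}\frac{\log s_*(p)}{\log p}\ \le\ \limsup_{p\to\infty}\frac{\log s_*(p)}{\log p}\ \le\ 1-\frac1\ell,$$

and both $k$ and $\ell$ are of order $\log(1/\delta)$.

*Remark 2.* If $\delta=p^{-\gamma}$ for a fixed $\gamma\in(0,1/3]$, Theorem 2 gives $(n\vee p)Ls\ge c_\gamma\,p^2/\log^{10}p$. The theorem applies equally to sparse and dense loadings. It thus covers a single coefficient, the difference of two coefficients, and the conditional mean at a given point.

## 3 Testing $H_0:\ a^\top\beta_*=g_0$ with quantum memory

The data remain classical. A *quantum test* carries a register of qubits between observations, and applies to it a quantum channel that may depend on the current observation.

Our register is $\mathbb C|0\rangle\oplus\mathbb C^d$, which fits in $\lceil\log_2(p+2)\rceil$ qubits. With $\eta=1/(12d)$, define

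$$A_i=I_d-\eta\,w_iw_i^\top\,\mathbf 1\{\eta\|w_i\|^2\le1\}.$$

Since $0\preceq A_i\preceq I_d$, the matrices $1\oplus A_i$ and $0\oplus(I_d-A_i^2)^{1/2}$ are the Kraus operators of a channel. For a unit vector $\zeta\in\mathbb R^d$ and an integer $T$, one *run* consists of three steps.

1. Prepare $(|0\rangle+|e_d\rangle)/\sqrt2$, and draw $t$ uniformly from $\{0,\dots,T-1\}$.
2. Apply the channels of $t$ fresh observations.
3. Measure $|0\rangle\langle\zeta|+|\zeta\rangle\langle0|$, and multiply the outcome by $\eta T$.

Let $\hat\omega(\zeta)$ be the average over independent runs. Guided by (1.3), we put $\tilde\theta=-\hat\omega(\bar a)/\hat\omega(e_d)$ and reject $H_0$ if $|\tilde\theta-g_0|>\delta/2$.

**Theorem 4.** *Let $p\ge p_0$ and $p^{-1/3}\le\delta\le1/2$. With $T=\lceil Cd\log(1/\delta)\rceil$ and $O(\delta^{-2}\log^2(1/\delta))$ runs, this test is $\delta$-reliable. It uses one pass, $O(p\,\delta^{-2}\log^3(1/\delta))$ observations, and $O(\log p)$ qubits and bits in total.*

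*Remark 3.* Given $\gamma>0$, fix $\delta$ so small that $2/k<\gamma$ in Theorem 2. For large $p$, a one-pass classical test with the sample size of Theorem 4 needs at least $p^{1-\gamma}$ bits. One with the memory size of Theorem 4 needs at least $p^{2-\gamma}$ observations.

## 4 Applications to other functionals

In this section $k$ is fixed and $p\to\infty$. Then $U^\top U\to I$ in probability, and hence

$$U^\top\Gamma_\tau^{-1}U=\big((U^\top U)^{-1}+M_\tau\big)^{-1}\to(I+M_\tau)^{-1}. \tag{4.1}$$

Let $W_\tau$ be the adjacency matrix of the path on $0,\dots,2k+1$, with weight $\tau$ on the middle edge and weight one on the others.

### 4.1 Testing an edge of a Gaussian graphical model

A small effect size can be traded for a larger condition number. Take $a=e_1$ and $M_\tau=100(2k+2)^3(\Delta-W_\tau)$, where $\Delta$ is the degree matrix of the full path. The Laplacian $\Delta-W_1$ has spectral gap at least $4/(2k+2)^2$. Thus every entry of $(2k+2)(I+M_1)^{-1}$ is within $1/400$ of one.

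By (4.1), the partial correlation of the first and last coordinates exceeds $0.99$ in absolute value at $\tau=1$, with probability tending to one. At $\tau=0$ it is zero. Theorem 1 shows that, over covariances with condition number $O(k^3)$, distinguishing these cases requires

$$(n\vee p)Ls\ge c_k\,p^{2-2/k}/\log^2p. \tag{4.2}$$

### 4.2 Estimating the noise variance

Take $M_\tau=(2I+W_\tau)/5$. By (1.3) and (4.1), $\sigma^2$ converges to the last of the pivots

$$\pi_0=7/5,\qquad \pi_j=7/5-(M_\tau)_{j-1,j}^2/\pi_{j-1},$$

all of which lie in $[1,7/5]$. The values of $\pi_{k+1}$ at $\tau=0$ and $\tau=1$ differ by at least $1/35$. Each later step multiplies the difference by at least $1/49$. Hence estimating $\sigma^2$ to within $49^{-k-1}/2$ with probability $2/3$ also requires (4.2). On the other hand, $1/\hat\omega(e_d)$ attains any fixed accuracy with $O(p)$ observations and $O(\log p)$ qubits.

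## Discussions

At linear sample size, an unknown design covariance raises the classical memory cost of one linear hypothesis from a constant to almost $p$ bits, while the quantum cost stays logarithmic. The numerical constants are far from optimal. At condition number two, Theorem 2 gives a polynomial memory bound only for $\delta\le49^{-4}$.

Two questions remain open. One is the constant multiplying $1/\log(1/\delta)$ in the memory exponent. The other is the sample size required when $s$ is much smaller than $p$. Our upper bound does not cover that range, and the true requirement may exceed $p^2/s$.

## References

Aaronson, S. and Ambainis, A. (2018). Forrelation: a problem that optimally separates quantum from classical computing. *SIAM J. Comput.*

Bansal, N. and Sinha, M. (2021). $k$-Forrelation optimally separates quantum and classical query complexity. *STOC.*

Brown, G., Bun, M. and Smith, A. (2022). Strong memory lower bounds for learning natural models. *COLT.*

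Campbell, E. (2019). Random compiler for fast Hamiltonian simulation. *Phys. Rev. Lett.*

Chen, X., Lee, J. D., Tong, X. T. and Zhang, Y. (2020). Statistical inference for model parameters in stochastic gradient descent. *Ann. Statist.*

Dagan, Y., Kur, G. and Shamir, O. (2019). Space lower bounds for linear prediction in the streaming model. *COLT.*

Dagan, Y. and Shamir, O. (2018). Detecting correlations with little memory and communication. *COLT.*

Dudeja, R. and Hsu, D. (2024). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. *Ann. Statist.*

Garg, S., Kothari, P. K. and Raz, R. (2020). Time-space tradeoffs for distinguishing distributions and applications to security of Goldreich's PRG. *RANDOM.*

Gavinsky, D., Kempe, J., Kerenidis, I., Raz, R. and de Wolf, R. (2008). Exponential separation for one-way quantum communication complexity, with applications to cryptography. *SIAM J. Comput.*

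Girish, U., Raz, R. and Tal, A. (2021). Quantum versus randomized communication complexity, with efficient players. *ITCS.*

Harrow, A. W., Hassidim, A. and Lloyd, S. (2009). Quantum algorithm for linear systems of equations. *Phys. Rev. Lett.*

Jain, R. and Nayak, A. (2014). The space complexity of recognizing well-parenthesized expressions in the streaming model: the index function revisited. *IEEE Trans. Inform. Theory.*

Janson, S. (1997). *Gaussian Hilbert Spaces.* Cambridge University Press.

Kallaugher, J., Parekh, O. and Voronova, N. (2024). Exponential quantum space advantage for approximating maximum directed cut in the streaming model. *STOC.*

Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. *NeurIPS.*

Le Gall, F. (2009). Exponential separation of quantum and classical online space complexity. *Theory Comput. Syst.*

Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

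Reingold, O., Steinke, T. and Vadhan, S. (2013). Pseudorandomness for regular branching programs via Fourier analysis. *RANDOM.*

Sharan, V., Sidford, A. and Valiant, G. (2019). Memory-sample tradeoffs for linear regression with small error. *STOC.*

Steinhardt, J. and Duchi, J. (2015). Minimax rates for memory-bounded sparse linear regression. *COLT.*

Ta-Shma, A. (2013). Inverting well conditioned matrices in quantum logspace. *STOC.*

Vershynin, R. (2018). *High-Dimensional Probability.* Cambridge University Press.

Zhao, H., Zlokapa, A., Neven, H., Babbush, R., Preskill, J., McClean, J. R. and Huang, H.-Y. (2026). Exponential quantum advantage in processing massive classical data. Preprint.

Zhu, Y. and Bradic, J. (2018). Linear hypothesis testing in dense high-dimensional linear models. *J. Amer. Statist. Assoc.*

## A Supplementary Materials

For a polynomial $H$ in independent standard Gaussian variables, the Wick polynomial $:\!H\!:$ is obtained by replacing each power $g^j$ by the monic Hermite polynomial $\mathrm{He}_j(g)$. This operation factorizes over disjoint sets of variables. We use two standard facts (Janson, 1997, Chapters 3 and 4). Let $B$ be a $D$-linear form and $g$ a standard Gaussian vector.

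**(W1)** $E\big(:\!B(g,\dots,g)\!:\big)^2\le D!\,\|B\|_F^2$.

**(W2)** If $g^{(1)},\dots,g^{(D)}$ are independent standard Gaussian vectors and $g=D^{-1/2}\sum_jg^{(j)}$, then

$$:\!B(g,\dots,g)\!:\ =D^{D/2}\,E\big[B(g^{(1)},\dots,g^{(D)})\mid g\big].$$

We also use Gaussian concentration: $\|\psi(g)-E\psi(g)\|_{L^b}\le C\sqrt b$ for every 1-Lipschitz function $\psi$. Finally, a $b\times d$ standard Gaussian matrix has expected operator norm at most $\sqrt b+\sqrt d$. See Vershynin (2018) for both facts.

### A.1 Proof of Theorem 1

We first establish three lemmas. Let $2\le b\le d\le N$ be integers such that $R=N/b$ is a power of two. Let $G$ be an $N\times d$ standard Gaussian matrix, divided into consecutive blocks $G_1,\dots,G_R$ of $b$ rows. Put

$$S=G^\top G,\qquad S_\alpha=G_\alpha^\top G_\alpha,\qquad \lambda=\sqrt{Nb}\,\log_2(2N).$$

A *contraction* is a $d\times d$ matrix of operator norm at most one. An *arc of length $h$* over a set $I$ of blocks is a matrix

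$$X(I)=\sum_{\alpha\in I}S_\alpha Q_1S_\alpha\cdots Q_{h-1}S_\alpha,$$

where $Q_1,\dots,Q_{h-1}$ are fixed contractions.

**Lemma 1.** *Let $X_1(I),\dots,X_j(I)$ be arcs of lengths $h_1,\dots,h_j$, and put $h=\sum_\nu h_\nu$ and $Z=\ :\!X_1(I)\otimes\dots\otimes X_j(I)\!:$. For every tensor $w$ with $\|w\|_F=1$,*

$$\|\langle w,Z\rangle\|_{L^b}\le(Ch)^h\,\big(b\sqrt{|I|}\big)^j\,(bd)^{(h-j)/2}.$$

*Proof.* The polynomial contains $2h$ occurrences of the Gaussian matrix. By (W2) and Jensen's inequality, we may remove the Wick ordering and replace the occurrences by independent copies, at the cost of a factor $(2h)^h$. The arcs become independent, and an arc of length $h_\nu$ takes the form

$$\tilde X=\sum_{\alpha\in I}A_\alpha^\top K_\alpha B_\alpha .$$

Here $A_\alpha,B_\alpha$ are $b\times d$ standard Gaussian matrices. The matrix $K_\alpha$ is a product of $h_\nu-1$ matrices of the form $G'QG''^\top$. All the Gaussian matrices are independent.

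Given $G'$, the matrix $G'QG''^\top$ has the law of $(G'QQ^\top G'^\top)^{1/2}\Xi$, where $\Xi$ is a $b\times b$ standard Gaussian matrix. Since $b\le d$, its operator norm has $L^b$ norm at most $C\sqrt{bd}$. By independence,

$$\big\|\,\|K_\alpha\|\,\big\|_{L^b}\le(C\sqrt{bd})^{h_\nu-1}.$$

Now let $w_{il}$, $1\le i,l\le d$, be fixed vectors in a Euclidean space, and put $Y=\sum_{i,l}\tilde X_{il}w_{il}$. Reshape $w$ as a matrix $\tilde w$ with rows indexed by $l$. Given all $K_\alpha$ and $B_\alpha$, the vector $Y$ is centered Gaussian with mean squared norm

$$V^2=\sum_{\alpha\in I}\|K_\alpha B_\alpha\tilde w\|_F^2.$$

Its conditional $L^b$ norm is therefore at most $C\sqrt b\,V$. The function $B_\alpha\mapsto\|B_\alpha\tilde w\|_F$ is $\|w\|_F$-Lipschitz and has mean square $b\|w\|_F^2$. Its $L^b$ norm is thus at most $C\sqrt b\,\|w\|_F$. Minkowski's inequality for $V^2$ in $L^{b/2}$ gives

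$$\big\|\,\|Y\|\,\big\|_{L^b}\le C^{h_\nu}\,b\sqrt{|I|}\,(bd)^{(h_\nu-1)/2}\,\|w\|_F.$$

Apply this inequality conditionally to the $j$ independent arcs, one at a time. At each step, the indices not yet contracted form the Euclidean space. $\square$

**Lemma 2.** *Let $q\ge2$ and $R=2^J$. The set $\{1,\dots,R\}^q$ has a partition into boxes $I_1\times\dots\times I_q$ of dyadic intervals such that, within each box, any two intervals are either disjoint or equal singletons, and*

$$\sum_{\rm boxes}\ \prod_{\nu=1}^q|I_\nu|^{1/2}\le q!\,4^q(J+1)^qR^{q/2}.$$

*Proof.* Consider a tuple $(\alpha_1,\dots,\alpha_q)$. If $\alpha_\nu$ equals another coordinate, put $I_\nu=\{\alpha_\nu\}$. Otherwise, let $I_\nu$ be the largest dyadic interval that contains $\alpha_\nu$ and no other coordinate. Dyadic intervals are nested or disjoint, so these intervals are disjoint or equal singletons. The parent of an interval of the second kind contains another of the intervals. It follows that every tuple in the box produces the same box, and so the boxes form a partition.

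Let $a_q(J)$ be the sum in the statement divided by $R^{q/2}$, and set $a_1(J)=1$. Clearly $a_q(0)=1$. Classifying tuples by the coordinates that fall in the left half gives

$$a_q(J)=2^{1-q/2}a_q(J-1)+2^{-q/2}\sum_{j=1}^{q-1}\binom qj a_j(J-1)\,a_{q-j}(J-1).$$

Both powers of two are at most one. The Catalan numbers satisfy $\mathsf C_{q-1}=\sum_{j=1}^{q-1}\mathsf C_{j-1}\mathsf C_{q-j-1}\le4^q$. Since $J^{q-1}+J^{q-2}\le(J+1)^{q-1}$, induction on $J$ yields $a_q(J)\le q!\,\mathsf C_{q-1}(J+1)^{q-1}$. $\square$

Call $F:\mathbb R^{N\times d}\to\{0,1\}$ *$b$-decomposable* if, for every partition of the rows into $j$ intervals, the set $\{F=1\}$ is a disjoint union of at most $2^{jb}$ sets that are products over those intervals.

**Lemma 3.** *Let $F$ be $b$-decomposable and suppose that $\lambda\le d$. There is an absolute constant $C_0\ge1$ such that, for all $h\ge2$ and all contractions $Q_1,\dots,Q_h$,*

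$$\big|E\big[F(G):\!\operatorname{tr}(SQ_1SQ_2\cdots SQ_h)\!:\big]\big|\le(C_0h^2)^h\,d\,\lambda^{h-1}.$$

*Proof.* Expand each factor as $S=\sum_\alpha S_\alpha$. This assigns a block to each of $h$ positions on a cycle. Call a link of the cycle *cut* if its two positions receive different blocks. We group the terms by their set of cut links. There are at most $2^h$ groups.

*No link is cut.* This group is the sum over $\alpha$ of the independent centered variables $:\!\operatorname{tr}(S_\alpha Q_1\cdots S_\alpha Q_h)\!:$. Each comes from a $2h$-linear form with squared norm $b^h\prod_e\|Q_e\|_F^2\le(bd)^h$. By (W1) and $d\le N$, the variance of the group is at most

$$(2h)!\,R\,(bd)^h=(2h)!\,d^2\,Nb\,(bd)^{h-2}\le(2h)^{2h}d^2\lambda^{2h-2}.$$

Since $|F|\le1$, its contribution is at most $(2h)^hd\lambda^{h-1}$.

*Some link is cut.* There are then $q\ge2$ cuts, which divide the cycle into $q$ arcs. The group is a sum over block tuples $(\alpha_1,\dots,\alpha_q)$ whose cyclically adjacent coordinates differ. The pattern of equalities is constant on each box of Lemma 2, so this index set is a union of boxes. The sum over one box is

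$$Y=\ :\!\operatorname{tr}\big(X_1(I_1)Q_1'\cdots X_q(I_q)Q_q'\big)\!:,$$

where the $Q'_\nu$ are the contractions on the cut links.

For each distinct interval $I$ of the box, let $Z_I=\ :\!\bigotimes_{\nu:I_\nu=I}X_\nu(I)\!:$. These tensors depend on disjoint sets of rows. The variable $Y$ is obtained by pairing all their indices through the matrices $Q'_\nu$. Adjacent arcs have different intervals, so every pairing joins two different tensors.

Any such pairing is bounded by the product of the Frobenius norms of the tensors. Indeed, absorbing $Q'_\nu$ into a tensor does not increase its norm. One may then merge the tensors one at a time, summing over all shared indices and using the Cauchy–Schwarz inequality.

The endpoints of the intervals divide the rows into at most $2q+1$ intervals. Hence $\{F=1\}$ is a disjoint union of at most $2^{(2q+1)b}$ product events. Let $\mathcal E$ be one of positive probability, and let $\mathcal E_I$ be its factor on $I$. Hölder's inequality gives

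$$\|E[Z_I\mid\mathcal E_I]\|_F\le P(\mathcal E_I)^{-1/b}\sup_{\|w\|_F=1}\|\langle w,Z_I\rangle\|_{L^b}.$$

The $Z_I$ are independent given $\mathcal E$, and $\prod_IP(\mathcal E_I)\ge P(\mathcal E)$. By Lemma 1,

$$|E[Y\mathbf 1_{\mathcal E}]|\le P(\mathcal E)^{1-1/b}\,(Ch)^h\,b^q\,(bd)^{(h-q)/2}\prod_\nu|I_\nu|^{1/2}.$$

Another application of Hölder's inequality shows that $\sum_{\mathcal E}P(\mathcal E)^{1-1/b}\le2^{2q+1}$. Summing over the boxes by Lemma 2, the group contributes at most

$$(Ch^2)^h\big((J+1)\,b\sqrt R\big)^q(bd)^{(h-q)/2}\le(Ch^2)^h\lambda^h.$$

Since $\lambda\le d$, summing over the groups proves the lemma. $\square$

**Proof of Theorem 1.** *Step 1: reduction to Lemma 3.* It suffices to prove the bound for each fixed seed. Put $b=Ls\vee2$. The hypothesis implies $b\le d$ if $c$ is small. Append unused observations until their number $N$ is the smallest $2^Jb\ge n\vee d$.

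The rejection indicator $F$ is $b$-decomposable. To see this, divide the rows into $j$ intervals, and record the state at the end of each interval in each pass. The record has at most $jb$ bits and determines the decision. The data produce a given record exactly when, in each pass, each interval takes its prescribed incoming state to its prescribed outgoing state. This is a product condition.

Put $\Lambda=3C_0(k+1)^2$ and $\rho=\mu\Lambda\lambda/d$. We have $\lambda^2\le C(n\vee p)Ls\log^2p$. For small $c$, the hypothesis therefore gives

$$\rho\le\frac{d^{-1/k}}{20\mu\Lambda}, \tag{A.1}$$

and in particular $\lambda\le d$.

*Step 2: derivatives of the rejection probability.* Let $f(\Gamma)=EF(G\Gamma^{1/2})$. Write $\partial_{il}$ for differentiation in $\Gamma$ along $e_ie_l^\top+e_le_i^\top$, and let $\mathcal D=(\partial_{il})$ be the matrix of these commuting operators. The joint density $\varphi_\Gamma$ of the sample satisfies the heat equation

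$$\partial_{il}\varphi_\Gamma=\sum_{t=1}^N\frac{\partial^2\varphi_\Gamma}{\partial w_{t,i}\,\partial w_{t,l}}.$$

Iterate this identity and substitute $w_t=\Gamma^{1/2}g_t$. Derivatives of the standard Gaussian density produce Hermite polynomials, so

$$\partial_{i_1l_1}\cdots\partial_{i_hl_h}f(\Gamma)=E\Big[F(G\Gamma^{1/2}):\!\prod_{e=1}^h(\Gamma^{-1/2}S\,\Gamma^{-1/2})_{i_el_e}\!:\Big].$$

In particular, each derivative of $f$ is bounded on $\{\Gamma\succeq I\}$. This justifies the differentiations and integrations by parts below.

The function $G\mapsto F(G\Gamma^{1/2})$ is again $b$-decomposable. If $\Gamma\succeq I$ and $Q$ is a contraction, so is $\Gamma^{-1/2}Q\Gamma^{-1/2}$. Lemma 3 thus gives, for all $\Gamma\succeq I$, $h\ge2$ and contractions $Q_e$,

$$\big|[\operatorname{tr}(\mathcal DQ_1\cdots\mathcal DQ_h)f](\Gamma)\big|\le B_h:=(C_0h^2)^hd\lambda^{h-1}. \tag{A.2}$$

*Step 3: integration by parts along the chain.* Fix $\tau$ and write $M=M_\tau$. Note that $\Gamma_\tau\succeq I$ for every $U$. For a sequence $j_1,\dots,j_h$, define

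$$\Pi=[\mathcal DP_{j_1}\mathcal D\cdots P_{j_{h-1}}\mathcal Df](\Gamma_\tau),\qquad V(j_1,\dots,j_h)=E\big[u_{k+1}^\top\Pi\,u_{j_h}\big].$$

Only the middle link depends on $\tau$, so $|\Psi'(\tau)|\le\mu|V(k)|$.

For a smooth function $\psi$, the chain rule and (2.1) give

$$\nabla_{u_j}\psi(\Gamma_\tau)=\sum_iM_{ji}\,[\mathcal D\psi](\Gamma_\tau)\,u_i.$$

If $1\le j_h\le2k$, Gaussian integration by parts in $u_{j_h}$ therefore yields

$$V(j_1,\dots,j_h)=\frac{\mathbf 1\{j_h=k+1\}}m\,E\operatorname{tr}(\Pi P_{j_h})+\frac1m\sum_iM_{j_hi}\,V(j_1,\dots,j_h,i). \tag{A.3}$$

The first term comes from differentiating the factor $u_{k+1}$, and the second from differentiating $\Pi$.

Start from $j_1=k$. Since $M$ is tridiagonal, every sequence with nonzero weight satisfies $|j_h-k|\le h-1$. Hence $1\le j_h\le2k$ for $h\le k$, and (A.3) can be applied $k$ times. The trace term vanishes at $h=1$. For $h\ge2$, the trace is bounded by (A.2).

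Each remaining term $V(j_1,\dots,j_{k+1})$ is the expectation of a trace as in (A.2), with last matrix $u_{j_{k+1}}u_{k+1}^\top$. By homogeneity, its absolute value is at most $B_{k+1}\,E\big[\|u_{j_{k+1}}\|\,\|u_{k+1}\|\big]\le B_{k+1}$. Using the row sums of $M$ and $d\le3m$, we obtain

$$|V(k)|\le\sum_{h=2}^k\frac{\mu^{h-1}B_h}{m^h}+\frac{\mu^kB_{k+1}}{m^k}\le\Lambda\sum_{h=2}^k\rho^{h-1}+\Lambda d\rho^k.$$

By (A.1), $|\Psi'(\tau)|\le\mu\Lambda(2\rho+d\rho^k)\le3/20$. Integrating over $\tau\in[0,1]$ completes the proof. $\square$

### A.2 Proof of Theorem 2

Take $M_\tau=(2I+W_\tau)/5$, with $W_\tau$ as in Section 4. Then $0\preceq M_\tau\preceq\frac45I$, and we may take $\mu=1$. Let $\mathcal G=\{\|U^\top U-I\|\le\delta\}$. Since $E\|U^\top U-I\|_F^2\le8k^2/m$, $\delta\ge p^{-1/3}$ and $k\le\log p$, we have $P(\mathcal G^c)\le1/20$ for $p\ge p_0$.

On $\mathcal G$, the spectrum of $\Gamma_\tau$ lies in $[1,2]$. So do the spectrum of $\Sigma_X$ and, by (1.3), the variance $\sigma^2$. The vector $\Sigma_X\beta_*$ is an off-diagonal block of $\Gamma_\tau-\frac32I$, which gives $\|\beta_*\|\le1/2$.

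At $\tau=0$, the matrix $\Gamma_\tau$ preserves $\operatorname{span}(\bar a)\oplus E_1$ and its orthogonal complement, and the latter contains $e_d$. By (1.3), $a^\top\beta_*=0$ exactly.

At $\tau=1$, the matrix $I+M_1$ is tridiagonal, with diagonal entries $7/5$ and off-diagonal entries $1/5$. Cramer's rule and Hadamard's inequality give

$$\big|(I+M_1)^{-1}_{0,2k+1}\big|=\frac{5^{-(2k+1)}}{\det(I+M_1)}\ge5\cdot49^{-(k+1)}\ge5\delta.$$

On $\mathcal G$, the resolvent identity shows that

$$\big\|\big((U^\top U)^{-1}+M_1\big)^{-1}-(I+M_1)^{-1}\big\|\le\frac{(1+\delta)\delta}{1-\delta}\le2\delta.$$

The identity in (4.1) and (1.3) now give $|a^\top\beta_*|\ge3\delta$.

Replacing $y_i$ by $y_i+g_0a^\top x_i$ uses no memory and adds $g_0a$ to $\beta_*$. On $\mathcal G$, the resulting model satisfies Assumption 1. It belongs to $H_0$ at $\tau=0$ and to $H_1$ at $\tau=1$. A $\delta$-reliable test applied to these data has

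$$\Psi(1)-\Psi(0)\ge\tfrac13-\tfrac1{10}>\tfrac3{20}.$$

The result follows from Theorem 1. $\square$

### A.3 Proof of Theorem 3

Take $p$ so large that $r\le p$, and put $K=14p/r$. The matrix $B=I_p-\frac23\Sigma_X$ satisfies $\|B\|\le1/3$. For a fixed vector $z$, Gaussian fourth moments give

$$\operatorname{Cov}\Big(\frac23\hat\Sigma_jz\Big)\preceq\frac{4\|z\|^2}pI_p,\qquad \operatorname{Cov}\Big(\frac1r\sum_t\xi_{jt}\xi_{jt}^\top z\Big)\preceq\frac{2\|z\|^2}rI_p.$$

It follows from (2.2) that $v_j=Bv_{j-1}+\eta_j$, where the $\eta_j$ are martingale differences with conditional covariance at most

$$\Big(\frac4p+\frac2r\Big(\frac19+4\Big)\Big)\|v_{j-1}\|^2I_p\preceq\frac{13}r\|v_{j-1}\|^2I_p.$$

Hence $E\|v_j\|^2\le K^j$, and Minkowski's inequality gives $E\|v\|^2\le K^{\ell-1}$. Summing the recursion, we obtain

$$E[\hat\theta\mid v]=\beta_*^\top\Sigma_Xv=\beta_*^\top(I-B^\ell)a+\sum_{j=1}^{\ell-1}\beta_*^\top(I-B^{\ell-j})\eta_j.$$

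The bias of $\hat\theta$ is thus at most $3^{-\ell}\le\delta/4$. The martingale sum has variance at most

$$\frac{16}9\cdot\frac{13}r\sum_{j=1}^{\ell-1}K^{j-1}\le\frac{2K^{\ell-1}}p.$$

Since $Ey_i^2\le4$, we also have $\operatorname{Var}(\hat\theta\mid v)\le24\|v\|^2/p$. As $K\le p^{1/\ell}$,

$$\operatorname{Var}(\hat\theta)\le26K^{\ell-1}/p\le26p^{-1/\ell}\to0.$$

It remains to account for finite precision. The procedure stores $(\ell-1)r+1$ running sums. With probability tending to one, all entries of the data and of the $\xi_{jt}$ are at most $p$ in absolute value. On this event, each stage is affine in the previously stored numbers, with coefficients of size $p^{O(1)}$. The stored numbers and the amplification of rounding errors are then both at most $p^{O(\ell)}$. Keeping $O(\ell\log p)$ bits per number changes $\hat\theta$ by $o(1)$. Both error probabilities tend to zero by Chebyshev's inequality. $\square$

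### A.4 Proof of Theorem 4

For $z\in\mathbb R^p$ and $t\in\mathbb R$,

$$\operatorname{Var}(z^\top x_i+ty_i)=(z+t\beta_*)^\top\Sigma_X(z+t\beta_*)+t^2\sigma^2.$$

Under Assumption 1, this gives $\frac13I\preceq\Gamma\preceq6I$. Thus $P(\eta\|w_i\|^2>1)\le P(\chi_d^2>2d)\le e^{-cd}$. By the Cauchy–Schwarz inequality, $EA_i=I-\eta\Gamma'$ with $\|\Gamma'-\Gamma\|\le Ce^{-cd}$. For $p\ge p_0$ we have $\frac14I\preceq\Gamma'\preceq6I$.

Let $\varrho$ be the density matrix of the register, and consider the $\mathbb C^d$ component of $\varrho|0\rangle$. Initially it equals $e_d/2$. The first Kraus operator fixes $|0\rangle$ and the second annihilates it, so each channel multiplies this component by $A_i$. Given $t$ and the data, the measurement outcome therefore has mean

$$2\operatorname{Re}\langle\zeta|\varrho|0\rangle=\zeta^\top A_t\cdots A_1e_d.$$

By independence of the observations, the output of one run has mean

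$$\eta\sum_{t=0}^{T-1}\zeta^\top(I-\eta\Gamma')^te_d=\zeta^\top\Gamma'^{-1}\big(I-(I-\eta\Gamma')^T\big)e_d.$$

This differs from $\zeta^\top\Gamma^{-1}e_d$ by at most $4e^{-\eta T/4}+Ce^{-cd}$. The difference is at most $\delta/40$ when $p_0$ and the constant in $T$ are large.

Each output is bounded by $\eta T=O(\log(1/\delta))$. By Chebyshev's inequality, $O(\delta^{-2}\log^2(1/\delta))$ runs ensure that, with probability at least $2/3$,

$$|\hat\omega(\zeta)-\zeta^\top\Gamma^{-1}e_d|\le\delta/20\qquad\text{for }\zeta\in\{\bar a,e_d\}.$$

On this event $\hat\omega(e_d)\ge1/4$. Write $\theta=a^\top\beta_*$, so that $|\theta|\le1$. By (1.3),

$$|\tilde\theta-\theta|=\frac{|\hat\omega(\bar a)+\theta\,\hat\omega(e_d)|}{\hat\omega(e_d)}\le\frac{2\delta}5<\frac\delta2,$$

and the test is $\delta$-reliable.

Each run uses fewer than $T$ observations, and all runs reuse the same register. Besides that register, the test stores a constant number of integer counters, each with $O(\log p)$ bits. $\square$
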